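\documentclass{amsart}

\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{lmodern}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\cur}[1]{[\![#1]\!]}

\title{Universality of calibrations and the faces of the Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The planes calibrated by a constant $k$-form make up a face of the Grassmannian. We determine which sets arise in this way. For each $k \geq 3$, the faces are exactly the nonempty compact real algebraic sets, up to polynomial isomorphism. In particular, every closed manifold is the face of a $3$-form. We also show that every real algebraic set is the singular set of an entire calibrated integral current in Euclidean space, and that the Bernstein problem for calibrated graphs of polynomial growth is undecidable in each dimension $k \geq 4$.
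\end{abstract}

\maketitle

\section{Introduction}

Following Harvey and Lawson \cite{HL}, a form $\phi \in \ext^k \R^N$ is called a calibration if $\phi(\xi) \leq 1$ for every $\xi$ in the Grassmannian $\bG(\R^N,k) \subset \ext_k \R^N$ of oriented $k$-planes. The set
\[
\bG(\phi) \coloneqq \{\xi \in \bG(\R^N,k) : \phi(\xi) = 1\},
\]
when it is nonempty, is a \emph{face} of the Grassmannian. A submanifold or integral current is calibrated by $\phi$ if its oriented tangent planes lie in $\bG(\phi)$, and it is then area-minimizing by Stokes' theorem. Each face is thus a first-order system of differential equations whose solutions minimize area.

The problem of describing the faces goes back to \cite[\S II.7]{HL}. For $k=2$, every face is a complex projective space. For $3$-planes in $\R^6$, work of Dadok and Harvey \cite{DH1} and of Morgan \cite{M} shows that a face is a point, a pair of points, a $2$-sphere or $\mathrm{SU}(3)/\mathrm{SO}(3)$. Harvey and Morgan classified the faces for $3$-planes in $\R^7$ in \cite{HM}, and self-dual forms on $\R^8$ are treated in \cite{DHM}. In higher dimensions, special families have been constructed from complex, quaternionic and spinorial structures, see for instance \cite{BH,DH2,Z}.

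One restriction holds in all dimensions. The Grassmannian is a compact real algebraic set and a face is a hyperplane section of it, so every face is compact and real algebraic. Our main result is that, from degree three on, there is no other restriction. Two real algebraic sets are called \emph{isomorphic} if there is a polynomial bijection between them with polynomial inverse.

\begin{Thm}
\label{thm:main}
Let $k \geq 3$. A nonempty real algebraic set is isomorphic to a face of $\bG(\R^N,k)$ for some $N$ if and only if it is compact.
\end{Thm}

By the Nash--Tognoli theorem \cite{T}, every closed smooth manifold is diffeomorphic to a nonsingular real algebraic set. This gives the following consequence.

\begin{Cor}
Every nonempty closed smooth manifold is diffeomorphic to the set of $3$-planes calibrated by some constant $3$-form.
\end{Cor}

The forms are explicit. Let $n \geq 2$, let $L \subset \R^{n \times n}$ be a linear space of symmetric matrices, and let $\Pi \colon \R^{n \times n} \to L$ be the orthogonal projection. On
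\[
\R^N = \C^n \oplus \R \oplus \R^{n \times n}, \qquad N = (n+1)^2,
\]
with coordinates $(x + \bi y, t, B)$, define
\begin{equation}
\label{eq:phi}
\phi_L \coloneqq \frac{4}{5} \sum_{a=1}^n dt \wedge dx_a \wedge dy_a + \frac{3}{5} \sum_{a,b=1}^n d(\Pi B)_{ab} \wedge dx_a \wedge dy_b .
\end{equation}
The relevant algebraic set consists of the projections of rank one in $L$,
\[
Z_L \coloneqq L \cap \{ee^T : e \in \R^n, \ |e| = 1\}.
\]

\begin{Thm}
\label{thm:explicit}
The form $\phi_L$ is a calibration with the following properties.
\begin{enumerate}
\item The map
\[
P \mapsto \xi_P \coloneqq \bigl(0, \tfrac{4}{5}, \tfrac{3}{5}P\bigr) \wedge \sum_{a,b} P_{ab}\, \partial_{x_a} \wedge \partial_{y_b}
\]
is an isomorphism from $Z_L$ onto $\bG(\phi_L)$.
\item Every connected smooth submanifold calibrated by $\phi_L$ is an open subset of an affine plane.
\item $\phi_L$ calibrates a nonempty closed submanifold of the flat torus $\R^N/\Z^N$ if and only if $qq^T \in L$ for some nonzero $q \in \Q^n$.
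\end{enumerate}
\end{Thm}

By (3), finding closed calibrated $3$-folds in flat tori includes the problem of finding rational points on projective varieties.

Theorem~\ref{thm:main} is a universality theorem in the sense of Mn\"ev \cite{Mn}. Encoding quadratic equations in the maximum set of a trilinear form is a known device in complexity theory, see \cite{N,HiL}. For an alternating form one must also control the planes that are tilted with respect to all the summands. This is the purpose of the K\"ahler term in \eqref{eq:phi}.

The singularities of calibrated currents are just as varied. If the ambient metric may be chosen freely, Liu realized every finite graph \cite{L1}, as well as fractal sets \cite{L2}, as singular sets of area-minimizing currents. Simon \cite{Si} realized arbitrary closed sets for stable minimal hypersurfaces, again in a suitable smooth metric. The next result keeps the Euclidean metric.

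\begin{Thm}
\label{thm:singular}
Let $Z \subset \R^n$ be a real algebraic set, $n \geq 2$. There is a $2n$-dimensional locally integral current without boundary in $\R^{4n}$ which is calibrated by a constant form, has real algebraic support, and whose singular set is congruent to $Z$.
\end{Thm}

As in \cite{L1}, where the approach is attributed to Bryant and De Lellis, the singularities arise from intersecting calibrated sheets. Here one sheet is complex and the other is special Lagrangian.

Finally, we consider calibrated graphs. We say that a calibration $\phi \in \ext^k \R^{k+m}$ has the \emph{Bernstein property} if every smooth map $u \colon \R^k \to \R^m$ of polynomial growth whose graph is calibrated by $\phi$ is affine.

\begin{Thm}
\label{thm:bernstein}
Let $k \geq 4$. No algorithm decides, for a given calibration of degree $k$ with rational coefficients, whether it has the Bernstein property.
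\end{Thm}

Undecidable problems for algebraic differential equations were derived from Hilbert's tenth problem by Adler \cite{A} and by Denef and Lipshitz \cite{DL}. We use their idea of detecting integers through power series solutions. The additional step is to represent an arbitrary polynomial vector field by a face of a Grassmannian of $4$-planes.

The ambient dimension is unbounded in all of these results, and we do not classify the faces for any fixed $N$. We also leave open the case $k=3$ of Theorem~\ref{thm:bernstein}, and whether fractal singular sets occur in the Euclidean metric.

\section{Preliminaries}

\subsection{Exterior algebras}

Let $X$ be a Euclidean vector space. We identify an oriented $k$-plane in $X$ with the product $v_1 \wedge \cdots \wedge v_k$ of an oriented orthonormal basis. Since $\bG(X,k)$ is invariant under $\xi \mapsto -\xi$, a calibration satisfies $|\phi(\xi)| \leq 1$. Matrices carry the inner product $\langle B,B' \rangle = \tr(B^TB')$.

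The following standard lemma raises the degree of a calibration without changing its face.

\begin{Lem}
\label{lem:cylinder}
Let $\phi \in \ext^k X$ be a calibration and let $r$ be the last coordinate of $X \oplus \R$. Then $\phi \wedge dr$ is a calibration and
\[
\bG(\phi \wedge dr) = \{\xi \wedge \partial_r : \xi \in \bG(\phi)\}.
\]
\end{Lem}

\begin{proof}
Every $(k+1)$-plane in $X \oplus \R$ contains a $k$-plane in $X$. It can therefore be written as $\xi \wedge v$, where $\xi \in \bG(X,k)$ and $v$ is a unit vector orthogonal to $\xi$ with $dr(v) \geq 0$. The claim follows from $(\phi \wedge dr)(\xi \wedge v) = \phi(\xi)\, dr(v)$.
\end{proof}

We will use a normal form adapted to an orthogonal splitting.

\begin{Lem}
\label{lem:splitting}
Let $X = U \oplus W$ be an orthogonal decomposition with $\dim U \geq 3$ and $W \neq 0$. Every $\xi \in \bG(X,3)$ can be written as
\[
\xi = (c_1u_1 + s_1w_1) \wedge (c_2u_2 + s_2w_2) \wedge (c_3u_3 + s_3w_3),
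\]
where $u_1,u_2,u_3 \in U$ are orthonormal, $w_1,w_2,w_3 \in W$ are unit vectors, $c_j, s_j \geq 0$ and $c_j^2 + s_j^2 = 1$.
\end{Lem}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $U$. Choose an oriented orthonormal basis $v_1,v_2,v_3$ of $\xi$ that diagonalizes the quadratic form $|\pi v|^2$. The vectors $\pi v_j$ are mutually orthogonal, so $\pi v_j = c_ju_j$ for an orthonormal triple $u_j$ and numbers $c_j \geq 0$. Now write $v_j - \pi v_j = s_jw_j$.
\end{proof}

\subsection{K\"ahler angles}

On $\C^N$, let $\omega(u,v) = \langle \bi u, v \rangle$ be the K\"ahler form. The Hermitian product is $\langle u,v \rangle + \bi \omega(u,v)$. For unit vectors $u,v$ we have
\begin{equation}
\label{eq:wirtinger}
|v \mp \bi u|^2 = 2 \mp 2\omega(u,v),
\end{equation}
so $|\omega(u,v)| \leq 1$, with equality exactly if $v = \pm \bi u$. We need only the following part of the normal form in \cite[Lemma~II.6.13]{HL}.

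\begin{Lem}
\label{lem:angles}
Let $m \geq 2$. Every $\xi \in \bG(\C^N,2m)$ has an oriented orthonormal basis $v_1, \dots, v_{2m}$, with dual basis $v^1, \dots, v^{2m}$, such that
\[
\omega|_\xi = \sum_{j=1}^m c_j\, v^{2j-1} \wedge v^{2j}, \qquad 1 \geq c_1 \geq \cdots \geq c_{m-1} \geq |c_m|.
\]
In particular, $\tfrac{1}{m!}\omega^m(\xi) = c_1 \cdots c_m$.
\end{Lem}

\begin{proof}
The canonical form of a skew-symmetric matrix gives an orthonormal basis with $c_1 \geq \cdots \geq c_m \geq 0$, and $c_1 \leq 1$ by \eqref{eq:wirtinger}. If this basis has the wrong orientation, replace $v_{2m}$ by $-v_{2m}$.
\end{proof}

\subsection{Real algebraic sets}

By taking a sum of squares, every real algebraic set $Z \subset \R^d$ is the zero set of a single polynomial $p$. Thus $Z = \{-p^2 \geq 0\}$, and Schm\"udgen's Positivstellensatz takes the following form.

\begin{Thm}[\cite{Sc}]
\label{thm:schmuedgen}
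If $Z = \{p = 0\}$ is compact and the polynomial $f$ is strictly positive on $Z$, then $f = \sigma_0 - \sigma_1p^2$, where $\sigma_0$ and $\sigma_1$ are sums of squares of polynomials.
\end{Thm}

\begin{Lem}
\label{lem:algebraic}
Every nonempty compact real algebraic set is isomorphic to $Z_L$ for some $n \geq 2$ and some linear space $L$ of symmetric $n \times n$ matrices.
\end{Lem}

\begin{proof}
Choose $R$ with $|z| < R$ on the given set $Z$. By Theorem~\ref{thm:schmuedgen}, there is a polynomial map $h$ with $R^2 - |z|^2 = |h(z)|^2$ on $Z$. The map $z \mapsto (z,h(z))/R$ is an isomorphism from $Z$ onto an algebraic subset of a unit sphere. We may therefore assume that $Z = \{p=0\}$ lies in the unit sphere.

Let $D \geq 1$ bound the degree of $p$. The map
\[
z \mapsto y = (y_1, \dots, y_D) = (z, z^{\otimes 2}, \dots, z^{\otimes D})
\]
is an isomorphism from $Z$ onto the set $Y$ defined by
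\[
y_{j+1} = y_1 \otimes y_j \quad (1 \leq j < D), \qquad \ell(y) = 0, \qquad |y|^2 = D,
\]
where $\ell$ is an affine function that represents $p$. Homogenize all these equations to degree two with a new variable $y_0$. They become equations $e^TQe = 0$ for $e = (y_0,y)$, with $Q$ in a finite set of symmetric matrices. Let $L$ be the space of symmetric matrices orthogonal to all these $Q$.

A unit vector $e$ satisfies $ee^T \in L$ exactly if it solves the homogenized equations. One of them is $|y|^2 = Dy_0^2$, which forces $y_0 \neq 0$. Hence $ee^T \in L$ exactly if $y_0 \neq 0$ and $y/y_0 \in Y$. Consequently,
\[
y \mapsto \frac{1}{1+D} \begin{pmatrix} 1 & y^T \\ y & yy^T \end{pmatrix}
\]
is a polynomial bijection from $Y$ onto $Z_L$, and its inverse is linear.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Write $\R^N = U \oplus W$ with $U = \C^n$ and $W = \R \oplus \R^{n \times n}$. For $u = x + \bi y$ and $v = x' + \bi y'$ in $U$, set
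\[
M(u,v) \coloneqq x y'^{\,T} - x' y^T, \qquad A(u,v) \coloneqq \bigl(\tfrac{4}{5}\omega(u,v), \tfrac{3}{5}\Pi M(u,v)\bigr) \in W.
\]
The entries of $M$ are the $2$-forms $dx_a \wedge dy_b$, and $\omega = \sum_a dx_a \wedge dy_a$. For $u_j \in U$ and $w_j \in W$, definition \eqref{eq:phi} therefore reads
\begin{multline}
\label{eq:phi_eval}
\phi_L(u_1 + w_1, u_2 + w_2, u_3 + w_3) \\
= \langle w_1, A(u_2,u_3) \rangle + \langle w_2, A(u_3,u_1) \rangle + \langle w_3, A(u_1,u_2) \rangle .
\end{multline}
We first estimate $A$ on pairs and on triples of vectors.

\begin{Lem}
\label{lem:A}
The map $A$ has the following properties.
\begin{enumerate}
\item If $u,v \in U$ are orthonormal, then $|A(u,v)| \leq 1$. Equality holds if and only if $u \wedge v = \pm\, e \wedge \bi e$ for a unit vector $e \in \R^n$ with $ee^T \in L$. In this case $A(u,v) = \pm\bigl(\tfrac{4}{5}, \tfrac{3}{5}ee^T\bigr)$, with the same sign.
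\item If $u_1,u_2,u_3 \in U$ are orthonormal, then
\[
|A(u_2,u_3)|^2 + |A(u_3,u_1)|^2 + |A(u_1,u_2)|^2 \leq \tfrac{43}{25} < 2 .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
By the triangle and Cauchy--Schwarz inequalities,
\[
|\Pi M(u,v)| \leq |M(u,v)| \leq |x||y'| + |x'||y| \leq 1.
\]
Together with $|\omega(u,v)| \leq 1$, this gives $|A(u,v)| \leq 1$. Equality holds exactly if $v = \pm \bi u$, $|M(u,v)| = 1$ and $M(u,v) \in L$. The matrix $M(u,\bi u) = xx^T + yy^T$ is positive semidefinite with trace $1$, so it has norm $1$ exactly if it has rank one. This means that $x$ and $y$ are multiples of one unit vector $e \in \R^n$. Then $u \wedge \bi u = e \wedge \bi e$ and $M(u,\bi u) = ee^T$, which proves (1).

In dimension three every $2$-form is simple, and its Euclidean norm equals its maximum on orthonormal pairs. Applied to the restriction of $\omega$, this shows
\[
\omega(u_2,u_3)^2 + \omega(u_3,u_1)^2 + \omega(u_1,u_2)^2 \leq 1.
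\]
The sum in (2) is thus at most $\tfrac{16}{25} + 3 \cdot \tfrac{9}{25} = \tfrac{43}{25}$.
\end{proof}

The role of the bound $2$ is explained by the next lemma. The maximum of the function $F$ below is known from the study of three-qubit states \cite{TPT}. We give a direct proof of the case we need.

\begin{Lem}
\label{lem:trig}
Let $a_1,a_2,a_3 \in [-1,1]$ satisfy $a_1^2 + a_2^2 + a_3^2 < 2$. If $c_j,s_j \geq 0$ and $c_j^2 + s_j^2 = 1$, then
\[
F \coloneqq a_1s_1c_2c_3 + a_2c_1s_2c_3 + a_3c_1c_2s_3 \leq 1 .
\]
If $F = 1$, there is an index $j$ with $a_j = s_j = 1$ and $s_l = 0$ for $l \neq j$.
\end{Lem}

\begin{proof}
Set $b_j \coloneqq \sqrt{1 - a_j^2}$ and $\mu \coloneqq c_2s_2c_3s_3$. The Cauchy--Schwarz inequality in $(s_1,c_1)$ yields
\[
F^2 \leq a_1^2c_2^2c_3^2 + (a_2s_2c_3 + a_3c_2s_3)^2 .
\]
Subtracting this from $1 = (c_2^2 + s_2^2)(c_3^2 + s_3^2)$, we obtain
\begin{equation}
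\label{eq:deficit}
1 - F^2 \geq S - 2\mu|a_2a_3|,
\end{equation}
where
\[
S \coloneqq \bigl(b_1^2c_2^2c_3^2 + s_2^2s_3^2\bigr) + \bigl(b_2^2s_2^2c_3^2 + b_3^2c_2^2s_3^2\bigr) \geq 2\mu(b_1 + b_2b_3).
\]
By hypothesis,
\[
(b_1 + b_2b_3)^2 \geq b_1^2 + b_2^2b_3^2 = 2 - a_1^2 - a_2^2 - a_3^2 + a_2^2a_3^2 > a_2^2a_3^2 .
\]
Hence $F \leq 1$, and $F = 1$ forces $\mu = 0$. In that case \eqref{eq:deficit} gives $S = 0$, and so $s_2s_3 = 0$. By symmetry, also $s_1s_2 = s_1s_3 = 0$. Thus all but one of the numbers $s_l$ vanish, and $1 = F = a_js_j$ for the remaining index $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Write $\xi \in \bG(\R^N,3)$ as in Lemma~\ref{lem:splitting}. By \eqref{eq:phi_eval}, the value $\phi_L(\xi)$ is the expression $F$ with
\[
a_1 = \langle w_1, A(u_2,u_3) \rangle, \quad a_2 = \langle w_2, A(u_3,u_1) \rangle, \quad a_3 = \langle w_3, A(u_1,u_2) \rangle .
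\]
Lemma~\ref{lem:A} verifies the hypotheses of Lemma~\ref{lem:trig}. Hence $\phi_L$ is a calibration.

If $\phi_L(\xi) = 1$, then after a cyclic permutation of the indices,
\[
\xi = w_1 \wedge u_2 \wedge u_3, \qquad w_1 = A(u_2,u_3), \qquad |A(u_2,u_3)| = 1.
\]
By Lemma~\ref{lem:A}(1), in which the two signs agree,
\begin{equation}
\label{eq:planes}
\xi = w \wedge e \wedge \bi e, \qquad w = \bigl(\tfrac{4}{5}, \tfrac{3}{5}ee^T\bigr) \in W,
\end{equation}
for a unit vector $e \in \R^n$ with $P = ee^T \in L$. That is, $\xi = \xi_P$. Conversely, \eqref{eq:phi_eval} shows that each plane of this form is calibrated. The map $P \mapsto \xi_P$ is polynomial, and it is inverted by the linear map
\[
P_{ab} = \tfrac{5}{4}(dt \wedge dx_a \wedge dy_b)(\xi_P).
\]
This proves (1).

Now let $\Sigma$ be a smooth calibrated submanifold. Locally, its tangent planes are given by \eqref{eq:planes} with a smooth map $e \colon \Sigma \to \R^n$. For a tangent vector $v$, the derivatives
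\[
D_ve \in \R^n, \qquad D_v(\bi e) = \bi D_ve \in \bi\R^n, \qquad D_vw \in W
\]
are normal to $\Sigma$, because $e$, $\bi e$, $w$ are unit vectors in three mutually orthogonal fixed subspaces. The symmetry of the second fundamental form gives
\[
D_we = D_ew, \qquad D_{\bi e}e = \bi D_ee .
\]
In each equation the two sides lie in orthogonal subspaces, so all four terms vanish. Thus $e$ is locally constant, which proves (2).

By (2), there is a closed calibrated submanifold in $\R^N/\Z^N$ if and only if one of the planes \eqref{eq:planes} has a basis in $\Q^N$. If it has, then so does its intersection $\R e$ with the coordinate subspace $\R^n$. Conversely, if $e$ is proportional to a rational vector $q$, then $ee^T = qq^T/|q|^2$ is rational, and $w, q, \bi q$ is a rational basis. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Faces are compact, and isomorphisms are homeomorphisms. Conversely, a nonempty compact real algebraic set is isomorphic to a face $\bG(\phi_L)$ by Lemma~\ref{lem:algebraic} and Theorem~\ref{thm:explicit}(1). This settles the case $k=3$. The general case follows by applying Lemma~\ref{lem:cylinder} $k-3$ times.
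\end{proof}

\section{Singular sets}

Let $\Omega$ be the standard holomorphic volume form on $\C^{2n}$. For $n=2$, the form in the next lemma is a Cayley calibration \cite{HL}. The statement for general $n$ is recorded in \cite[\S1]{Z}. We include the short argument.

\begin{Lem}
\label{lem:sum}
For $n \geq 2$, the form $\psi \coloneqq \Re\Omega + \tfrac{1}{n!}\omega^n$ is a calibration on $\C^{2n}$. It calibrates $\R^{2n}$ and every complex $n$-plane.
\end{Lem}

\begin{proof}
Take a basis of $\xi \in \bG(\C^{2n},2n)$ as in Lemma~\ref{lem:angles}, and set $s_j \coloneqq \sqrt{1-c_j^2}$. The number $|\Omega(\xi)|^2$ is the determinant of the Hermitian Gram matrix of this basis, so
\[
|\Omega(\xi)|^2 = \det\bigl(\delta_{jl} + \bi\omega(v_j,v_l)\bigr) = s_1^2 \cdots s_n^2 .
\]
Therefore
\[
|\psi(\xi)| \leq s_1 \cdots s_n + |c_1 \cdots c_n| \leq s_1s_2 + |c_1c_2| \leq 1.
\]
On a complex plane all $c_j$ equal $1$, and on $\R^{2n}$ we have $\omega = 0$ and $\Omega = 1$.
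\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Write $Z = \{p=0\}$ with a real polynomial $p$, and define
\[
\Gamma \coloneqq \bigl\{(z, \bi p(z), 0, \dots, 0) : z \in \C^n\bigr\} \subset \C^n \times \C \times \C^{n-1} = \C^{2n}.
\]
This is a properly embedded complex submanifold of complex dimension $n$. By Lemma~\ref{lem:sum}, the current
\[
T \coloneqq \cur{\Gamma} + \cur{\R^{2n}}
\]
is calibrated by $\psi$. It has no boundary, and its support $\Gamma \cup \R^{2n}$ is real algebraic. A point of $\Gamma$ is real exactly if $z \in \R^n$ and $p(z) = 0$. Hence
\[
\Gamma \cap \R^{2n} = Z \times \{0\}.
\]
Away from this set, $T$ is an embedded submanifold with multiplicity one. Through each point of this set, the support contains two $2n$-dimensional submanifolds with different tangent planes, one complex and one Lagrangian. The support is not a $2n$-dimensional submanifold near such a point. So the singular set of $T$ is $Z \times \{0\}$.
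\end{proof}

\section{Calibrated graphs}

We first show that any family of constant holomorphic $2$-forms cuts a face out of the complex Grassmannian. The positivity of forms $\eta \wedge \bar\eta$ and its relation to Wirtinger's inequality were studied by Harvey and Knapp \cite{HK}. For a complex bilinear alternating form $\eta$ on $\C^N$, let $\|\eta\|$ be the maximum of $|\eta(u,v)|$ over unit vectors.

\begin{Prop}
\label{prop:subface}
Let $\eta_1, \dots, \eta_J$ be complex bilinear alternating forms on $\C^N$, and let $\varepsilon > 0$ satisfy $12\,\varepsilon \sum_l \|\eta_l\|^2 < 1$. Then
\[
\phi \coloneqq \tfrac{1}{2}\omega^2 - \varepsilon \sum_{l=1}^J \eta_l \wedge \bar\eta_l
\]
is a calibration. It calibrates exactly the complex $2$-planes, with their complex orientation, on which all $\eta_l$ vanish.
\end{Prop}

\begin{proof}
Take a basis of $\xi \in \bG(\C^N,4)$ as in Lemma~\ref{lem:angles} and put
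\[
\delta_1 \coloneqq v_2 - \bi v_1, \qquad \delta_2 \coloneqq v_4 - \bi v_3 .
\]
Since $1 \geq c_1 \geq |c_2|$, we have $c_1 + c_2 \geq 2c_1c_2$. With \eqref{eq:wirtinger}, this gives
\begin{equation}
\label{eq:delta}
(|\delta_1| + |\delta_2|)^2 \leq 2\bigl(|\delta_1|^2 + |\delta_2|^2\bigr) = 4(2 - c_1 - c_2) \leq 8(1 - c_1c_2).
\end{equation}
Let $\eta$ be one of the given forms and write $\eta_{ab} \coloneqq \eta(v_a,v_b)$. Complex bilinearity implies
\begin{align*}
\eta_{12} - \eta_{34} & = \eta(v_1,\delta_1) - \eta(v_3,\delta_2), \\
\eta_{13} + \eta_{24} & = \eta(\delta_1,v_4) + \bi\eta(v_1,\delta_2), \\
\eta_{14} - \eta_{23} & = \eta(v_1,\delta_2) - \eta(\delta_1,v_3).
\end{align*}
Each of these numbers has modulus at most $\|\eta\|(|\delta_1| + |\delta_2|)$. Using the inequality $2\Re(\alpha\bar\beta) \geq -\tfrac{1}{2}|\alpha-\beta|^2$ and \eqref{eq:delta}, we find
\begin{align*}
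(\eta \wedge \bar\eta)(\xi) & = 2\Re\bigl(\eta_{12}\bar\eta_{34} - \eta_{13}\bar\eta_{24} + \eta_{14}\bar\eta_{23}\bigr) \\
& \geq -\tfrac{1}{2}\bigl(|\eta_{12} - \eta_{34}|^2 + |\eta_{13} + \eta_{24}|^2 + |\eta_{14} - \eta_{23}|^2\bigr) \\
& \geq -12\|\eta\|^2(1 - c_1c_2).
\end{align*}
Consequently,
\[
1 - \phi(\xi) \geq \Bigl(1 - 12\,\varepsilon\sum_l \|\eta_l\|^2\Bigr)(1 - c_1c_2) \geq 0 .
\]
If $\phi(\xi) = 1$, then $c_1 = c_2 = 1$, so $\xi = v_1 \wedge \bi v_1 \wedge v_3 \wedge \bi v_3$ is complex. On such a plane,
\[
\phi(\xi) = 1 - 4\varepsilon\sum_l |\eta_l(v_1,v_3)|^2,
\]
which proves the last assertion.
\end{proof}

The next step converts an ordinary differential equation into such a family of $2$-forms.

\begin{Prop}
\label{prop:ode}
Let $V_1, \dots, V_q, P \in \Z[x_1, \dots, x_q]$ with $V_1 = 1$. From these data one can compute a calibration $\phi$ of degree $4$ with rational coefficients such that the following are equivalent.
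\begin{enumerate}
\item $\phi$ does not have the Bernstein property.
\item There is a polynomial curve $x \colon \C \to \C^q$ with $x' = V(x)$ and $P(x) = 0$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $D \geq 1$ bound the degrees of $P$ and of all $V_j$. Consider the complex vector space $\C^2 \times \C^m$ with coordinates $t,s$ on the first factor and coordinates
\[
h, \qquad g_j \quad (1 \leq j \leq q), \qquad f_\mu \quad (1 \leq \deg\mu \leq D)
\]
on the second, where $\mu$ runs through the monomials in $x_1, \dots, x_q$. For the constant monomial set $f_1 \coloneqq t$. By linearity, this defines a linear function $f_Q$ for every polynomial $Q$ of degree at most $D$. Let $\eta_1, \dots, \eta_J$ be the forms
\begin{align}
& ds \wedge dh, \quad dt \wedge df_\mu && (1 \leq \deg\mu \leq D), \label{eq:form1} \\
& df_\mu \wedge dg_j - df_{\mu x_j} \wedge ds && (0 \leq \deg\mu < D, \ 1 \leq j \leq q), \label{eq:form2} \\
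& dg_j \wedge ds - df_{V_j} \wedge dh && (1 \leq j \leq q), \label{eq:form3} \\
& df_P \wedge ds . \label{eq:form4}
\end{align}
They have integer coefficients, and $\|\eta_l\|$ is at most the sum of the absolute values of the coefficients of $\eta_l$. So we can compute a rational $\varepsilon$ for which Proposition~\ref{prop:subface} applies. Let $\phi$ be the resulting calibration.

The graph of a smooth map $u \colon \C^2 \to \C^m$ is calibrated by $\phi$ exactly if $u$ is holomorphic and the forms \eqref{eq:form1}--\eqref{eq:form4} vanish on the graph. By Liouville's theorem, such a map has polynomial growth exactly if it is a polynomial. We now solve these equations, regarding $h$, $g_j$ and $f_\mu$ as polynomials in $(t,s)$.

The vanishing of \eqref{eq:form1} means that $h = h(s)$ and $f_\mu = f_\mu(t)$. Set $x_j(t) \coloneqq f_{x_j}'(t)$. The vanishing of \eqref{eq:form2} then means that $f_\mu' \, \partial_sg_j = f_{\mu x_j}'$. By the case $\mu = 1$ and induction on the degree, this is equivalent to
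\begin{equation}
\label{eq:solution}
g_j = s\,x_j(t) + \gamma_j(t), \qquad f_\mu'(t) = \mu(x(t)),
\end{equation}
for some polynomials $\gamma_j$. The remaining conditions \eqref{eq:form3} and \eqref{eq:form4} become
\[
s\,x_j'(t) + \gamma_j'(t) = V_j(x(t))\,h'(s), \qquad P(x(t)) = 0 .
\]
For $j=1$, differentiation with respect to $s$ gives $x_1'(t) = h''(s)$. Hence $h'(s) = \alpha s + \beta$ for constants $\alpha,\beta \in \C$, and the system reduces to
\begin{equation}
\label{eq:reduced}
x' = \alpha V(x), \qquad \gamma' = \beta V(x), \qquad P(x) = 0 .
\end{equation}
If $\alpha = 0$, then $x$ is constant, and $u$ is affine by \eqref{eq:solution} and \eqref{eq:reduced}. If $\alpha \neq 0$, then $t \mapsto x(t/\alpha)$ is a curve as in (2). Thus (1) implies (2).

Conversely, given a curve as in (2), set
\[
h = \tfrac{1}{2}s^2, \qquad g_j = s\,x_j(t), \qquad f_\mu = \int_0^t \mu(x(\tau))\,d\tau .
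\]
This polynomial map is not affine, and its graph is calibrated by $\phi$.
\end{proof}

Polynomial solutions detect the set $\N = \{0,1,2,\dots\}$ as follows.

\begin{Lem}
\label{lem:integer}
For $\nu \in \C$, the equation
\begin{equation}
\label{eq:integer}
y'' = \tau^2y' - (3\nu+2)\tau y + 2
\end{equation}
has a polynomial solution $y(\tau)$ if and only if $\nu \in \N$.
\end{Lem}

\begin{proof}
For $y = \sum_{j \geq 0} a_j\tau^j$, the equation is equivalent to
\[
a_2 = 1, \qquad (j+3)(j+2)\,a_{j+3} = (j - 3\nu - 2)\,a_j \quad (j \geq 0).
\]
For $j = 3l+2$, the factor on the right is $3(l - \nu)$. If $\nu \notin \N$, then $a_{3l+2} \neq 0$ for all $l$. If $\nu \in \N$, the choice $a_0 = a_1 = 0$ gives a polynomial of degree $3\nu+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernstein}]
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, no algorithm decides whether a given $P \in \Z[\nu_1, \dots, \nu_r]$ has a zero in $\N^r$. Given $P$, take the variables $x = (\tau, \nu, y, z) \in \C \times \C^r \times \C^r \times \C^r$ and the polynomial vector field $V$ defined by
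\[
\tau' = 1, \qquad \nu_j' = 0, \qquad y_j' = z_j, \qquad z_j' = \tau^2z_j - (3\nu_j+2)\tau y_j + 2 .
\]
Along a trajectory, $\tau$ is the time variable up to a translation, $\nu$ is constant, and $y_j$ solves \eqref{eq:integer} with parameter $\nu_j$. By Lemma~\ref{lem:integer}, there is a polynomial trajectory with $P(\nu) = 0$ if and only if $P$ has a zero in $\N^r$. So the calibration $\phi$ from Proposition~\ref{prop:ode} has the Bernstein property exactly if $P$ has no such zero. This proves the theorem for $k=4$.

For $k > 4$, add coordinates $r_1, \dots, r_{k-4}$ to the domain and consider the form $\phi \wedge dr_1 \wedge \cdots \wedge dr_{k-4}$. By Lemma~\ref{lem:cylinder}, it calibrates the graph of a map $u$ if and only if $u$ is independent of the new coordinates and its graph over $\R^4$ is calibrated by $\phi$. Hence it has the Bernstein property exactly if $\phi$ does.
\end{proof}

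\end{document}
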